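# Picard numbers of cyclic covers and Mordell–Weil groups over maximal abelian extensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every smooth complex quasi-projective variety and every unit $f$ on it that is not a proper power, we prove that the Picard number of the cyclic cover $z^n=f$ is an explicit linear function of $n$ plus a periodic function. The main step is that every abelian variety over a complex function field has bounded rank, modulo constant points, in every Kummer tower. If it has no isotrivial factor, its group of points over the maximal abelian extension unramified outside a finite set is finitely generated.

## 1. Results

For a smooth complex variety $X$, let $\rho(X)$ be the dimension of the span of the divisor classes in $H^2(X,\mathbb Q)$. Let $X$ be connected and quasi-projective, let $f$ be a unit on $X$ that is not a proper power, and put $X_n=\{z^n=f\}$. The Betti numbers of $X_n$ are governed by Alexander modules. The Picard number is not topological, and we determine its growth.

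Let $X\to C$ be the map to the smooth projective curve whose function field is the algebraic closure of $\mathbb C(f)$ in $\mathbb C(X)$. Put $\kappa=\sum_b(m_b-1)$, where the sum is over the nonempty fibres and $m_b$ is the number of irreducible components.

**Theorem A.** *The function $n\mapsto\rho(X_n)-\kappa n$ is periodic.*

For example, let $f$ be a polynomial such that every $f-t$ is irreducible. Then the divisor class groups of the hypersurfaces $z^n=f$ have bounded rank modulo algebraic equivalence.

Now let $K$ be the function field of a complex curve and $A/K$ an abelian variety. For $K'/K$ finite, let $\mathrm{LN}(A,K')$ be $A(K')$ modulo the complex points of the $K'/\mathbb C$-trace. It is finitely generated by the Lang–Néron theorem.

**Theorem B.** *For every $A$ and every $f\in K^\times$, the rank of $\mathrm{LN}(A,K(f^{1/n}))$ is bounded independently of $n$.*

For a finite set $S$ of places, let $K_S^{\rm ab}$ be the maximal abelian extension of $K$ unramified outside $S$.

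**Theorem C.** *If $A$ has no isotrivial factor, then $A(K_S^{\rm ab})$ is finitely generated. In particular, $E(\bigcup_n\mathbb C(t^{1/n}))$ is finitely generated for every non-isotrivial elliptic curve $E/\mathbb C(t)$.*

**Corollary D.** *A non-isotrivial curve of genus at least $2$ over $K$ has finitely many points over $K_S^{\rm ab}$.*

Theorem C needs a hypothesis: the tautological point of the constant Jacobian of $K$ becomes infinitely divisible in $K_S^{\rm ab}$. For isotrivial $A$ we treat only Kummer towers. All our bounds depend on $A$.

### Previous results

Picard numbers of cyclic covers were known for very general branch divisors, by Noether–Lefschetz theory (see [KR]). They were also known for special equations, such as Delsarte surfaces [Sh] and certain surfaces dominated by products of curves [Be, U3, UZ]. I know of no earlier result like Theorem A for arbitrary $f$.

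Bounded rank over $\mathbb C(t^{1/n})$ was proved for special classes by Shioda [Sh], Stiller [St], Fastenberg [Fa], Berger [Be] and Ulmer [U3], and in prime-power towers by Ulmer–Zarhin [UZ]. Ulmer suggested on heuristic grounds that it might always hold [U2, §9.7]. It fails in characteristic $p$ [U1].

For general abelian covers, the bounds of Silverman [Sil], Ellenberg [El], Pacheco [Pa] and Pál [Pál] exploit the Galois group of the constant field. Over $\mathbb C$ they are linear in the degree of the cover. Ellenberg and Pacheco obtained boundedness in $\mathbb Z_\ell$-towers, for large $\ell$, under a hypothesis on a Galois image. Silverman [Sil, §1] asked whether the rank of a non-isotrivial elliptic curve can go to infinity in an unramified abelian tower.

Theorem B confirms Ulmer's heuristic. Theorem C answers Silverman's question in the negative.

### Method

We start from the idea of [El] and [Pa, §§3–4]. Points inject into a cohomology group whose character components have bounded dimension, by an Euler characteristic formula. After specialization to characteristic $p$, Frobenius carries the $\chi$-component to the $\chi^p$-component.

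We apply this to crystalline cohomology modulo a prime $p$ of size about $\log n$. The Frobenius orbit of an algebraic class must stay in the Hodge filtration. We show that, averaged over $\chi$, each step of the orbit imposes a new linear condition. Bounded dimension then gives a contradiction.

We also use the Čech formulas of Deligne–Illusie [DI], Manin's operator [Ma], and Galois conjugation to avoid unitary factors, as in Chai [Ch]. Costa and Sertöz [CS] use Frobenius-stable subspaces of the Hodge filtration to bound individual Picard numbers. Lemma 6 is in the spirit of Raynaud's argument modulo $p^2$ [Ra].

## 2. Twisting the divided Frobenius

Let $p$ be odd, $k=\overline{\mathbb F}_p$ and $W=W(k)$. Let $C/W$ be a smooth projective curve with connected fibres. Let $\emptyset\ne S\subset D$ be finite sets of disjoint sections, and put $\Omega=\Omega^1_{C/W}(D)$.

### 2.1. Data

A *datum* is a locally free logarithmic $F$-crystal $(H,\nabla,\Phi)$ on $(C,D)$, with a subbundle $F\subset H$ such that $\Phi(F)\subset pH$.

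Explicitly, cover $C_k$ by affine opens $U_0=C_k\setminus D$ and $U_1$. Choose logarithmic Frobenius lifts $\sigma_i$ on the corresponding formal opens. Then $\Phi$ consists of horizontal $\sigma_i$-semilinear maps $\Phi_i$ with $\Phi_1-\Phi_0=T\nabla$ on the overlap. Here, in a local coordinate $t$,
$$T(h\,dt)=\sum_{r\ge0}\Phi_0(\nabla_{d/dt}^rh)\,\frac{(\sigma_1t-\sigma_0t)^{r+1}}{(r+1)!}.$$

A de Rham $1$-cocycle is a triple $(\eta_0,\eta_1,h)$ with $\eta_1-\eta_0=\nabla h$. Frobenius sends it to $(\Phi_0\eta_0,\Phi_1\eta_1,\Phi_0h+T\eta_1)$, which is divisible by $p$ if $h\in F$.

Dividing $\Phi_i|_F$, $\Phi_i|_{H\otimes\Omega}$ and $T$ by $p$ and reducing modulo $p$ gives $p$-linear maps
$$\alpha_i:F\to H,\qquad \beta_i:H\otimes\Omega\to H\otimes\Omega,\qquad \tau:H\otimes\Omega\to H.$$
The maps $\beta_i$ and $\tau$ kill $F\otimes\Omega$, and
$$\nabla\alpha_i=\beta_i\nabla,\qquad \alpha_1-\alpha_0=\tau\nabla,\qquad \beta_1-\beta_0=\nabla\tau. \tag{1}$$

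For a line bundle $L$ on $C_k$ with a logarithmic connection, put
$$Y(L)=\mathbb H^1(F\otimes L\to H\otimes\Omega\otimes L),\qquad M(L)=\mathbb H^1(H\otimes L\to H\otimes\Omega\otimes L).$$
The kernel of the natural map $\iota:Y(L)\to M(L)$ is the image of $H^0((H/F)\otimes L)$.

Give $L^p$ the canonical connection, for which all $p$-th powers are horizontal. Twists of $L^p$ by divisors supported on $D$ inherit logarithmic connections. Set $\alpha_i(h\otimes\ell)=\alpha_i(h)\otimes\ell^p$, and similarly for $\beta_i$ and $\tau$. The relations (1) persist, because $\beta_i$ and $\tau$ kill $h\otimes\nabla\ell$ for $h\in F$. Hence
$$\Psi(\eta_0,\eta_1,h)=(\beta_0\eta_0,\ \beta_1\eta_1,\ \alpha_0h+\tau\eta_1)$$
defines a $p$-linear map $\Psi:Y(L)\to M(L^p)$. We also write $\Psi$ for its composite with $M(L^p)\to M(L^p(d))$, for $d\ge0$ supported on $S$.

### 2.2. Orbits

Let $\mathfrak P$ be the group of pairs $(L,s)$ with $L\in\operatorname{Pic}(C_k)$, $s\in\mathbb R^S$ and $\deg L+\sum s_x=0$, modulo $(L,s)\sim(L(d),s-d)$ for $d\in\mathbb Z^S$. Write $|s|=\sum|s_x|$. For $g=(L,s)$ and $j\ge1$, put
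$$L_j(g)=L^{p^j}(\lfloor p^js\rfloor).$$
Its degree lies in $[-|S|,0]$, and $L_j(g)^p\subset L_{j+1}(g)$ horizontally. Define subspaces $P_j(g)\subset Y(L_j(g))$ by
$$P_1(g)=Y(L_1(g)),\qquad P_{j+1}(g)=\iota^{-1}\Psi(P_j(g)).$$
Note that $P_j(g)$ depends only on $L$ and $\lfloor p^js\rfloor$.

### 2.3. Cyclic covers

Let $C'\to C$ be a tame cyclic cover over $W$, with connected fibres and étale outside $S$. Suppose its group $\Gamma$ has order $n$ prime to $p$.

Decompose $\mathcal O_{C'_k}=\bigoplus_\chi L_\chi$ under $\Gamma$. A local generator of $L_\chi$ at $x\in S$ has order $s_x(\chi)\in[0,1)$, for the valuation normalized on $C_k$. The map $\chi\mapsto(L_\chi,s(\chi))$ is a homomorphism to $\mathfrak P$. It is injective because $H^0(\mathcal O_{C'_k})=k$. We identify the character group with its image $G$. Multiplication of functions identifies $L_j(\chi)$ with $L_{\chi^{p^j}}$, compatibly with connections.

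Let $Y'$ and $M'$ be the first hypercohomology groups of the two complexes $F\to H\otimes\Omega$ and $H\to H\otimes\Omega$ pulled back to $C'$, over $W$.

**Lemma 1.** *Suppose $M'$ is torsion-free and $c\in Y'$ satisfies $\Phi(\iota c)=p\,\iota c$. Let $c_\chi\in Y(L_\chi)$ be the components of its reduction. Then $\Psi(c_\chi)=\iota c_{\chi^p}$. In particular, $c_{\chi^{p^j}}\in P_j(\chi)$ for all $j\ge1$.*

*Proof.* The cover is log étale, so the $\sigma_i$ lift uniquely to it, and $\Omega$ pulls back to its sheaf of logarithmic differentials. Since $M'$ is torsion-free, the divided Frobenius of $c$ equals $\iota c$. Modulo $p$, the lifts act on each $L_\chi$ by $\ell\mapsto\ell^p$. So the divided Frobenius reduces to $\Psi$ on each component. ∎

## 3. Averaging

**Proposition 2.** *Let $G\subset\mathfrak P$ be a finite subgroup. Suppose that every $Y(L_j(g))$, for $g\in G$, has dimension at most $R$ and that $\iota$ is injective on it. Let $m,B\ge1$ be integers and $0<\delta\le1$. Suppose $G$ contains $(\mathcal O,\lambda)$ with $0<|\lambda|\le\delta p^{-m-1}$.*

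*Then there are $1\le j\le m$ and a positive multiple $v$ of $\lambda$, with $\delta/2<|v|\le\delta$, such that the following holds for all $g=(L,s)\in G$ outside a set of proportion at most $(B+1)R/m+B/p$. Put*
$$N_i=L^{p^{j+1}}(\lfloor p^{j+1}s+iv\rfloor),\qquad 0\le i\le B.$$
*Every $c_0\in P_{j+1}(g)$ extends to a sequence $c_i\in Y(N_i)$ in which $c_i$ and $c_{i+1}$ have the same image in $M(N_i+N_{i+1})$.*

Sums and intersections of the $N_i$ are taken inside the rational sections of $L^{p^{j+1}}$.

*Proof.* Put $r_j(g)=\dim P_j(g)$. Since $\iota$ is injective, $R\ge r_1\ge r_2\ge\cdots\ge0$. Choose $j\le m$ such that $r_j-r_{j+1}$ has mean at most $R/m$ on $G$. Choose a positive integer multiple $\lambda'$ of $\lambda$ such that $v=p^{j+1}\lambda'$ has the required size. Put $g_i=(L,s+i\lambda')$.

Discard $g$ if $r_{j+1}(g_i)<r_j(g_i)$ for some $0\le i\le B$. By translation invariance, this discards a proportion at most $(B+1)R/m$.

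Also discard $g$ if $\lfloor p^j(s+i\lambda')\rfloor$ is not constant for $0\le i\le B$. The number $p^js_x$ is uniformly distributed on a finite subgroup of $\mathbb R/\mathbb Z$ containing $p^j\lambda'_x$. So its floor changes with probability at most $Bp^j|\lambda'_x|$. In total this discards a proportion at most $B/p$.

For a remaining $g$, all the $g_i$ have the same $L_j$ and the same $P_j$, and $L_{j+1}(g_i)=N_i$. The equality $r_{j+1}(g_i)=r_j(g_i)$ forces $\Psi(P_j)\subset\iota Y(N_i)$ in $M(N_i)$. Write $\iota c_0=\Psi(c)$ with $c\in P_j$, and define $c_i$ by $\iota c_i=\Psi(c)$. All the $\iota c_i$ come from the single class $\Psi(c)\in M(L_j^p)$. ∎

**Parameters.** For a cover of large degree $n$, take $m=\lceil(\log\log n)^2\rceil$ and a prime $p\nmid n$ with $\log n\le p\le(\log n)^2$. By Chebotarev's theorem we may require $p$ to split completely in a fixed number field. Since Euler's function satisfies $\varphi(n)\gg n/\log\log n$, we have
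$$p^{O(m)}=n^{o(1)},\qquad \frac1m+\frac1p=o\!\left(\frac{\varphi(n)}n\right). \tag{2}$$
From now on, all implied constants are independent of $n$ and $p$.

## 4. Abelian varieties with no isotrivial factor

**Proposition 3.** *If $A$ has no isotrivial factor, then $A(K_S^{\rm ab})$ has finite rank.*

We may enlarge $S$, and we may replace $K$ by a finite extension and $S$ by its preimage. So assume that $S\neq\emptyset$ and that, up to isogeny, $A\ne0$ lies in the Jacobian $J$ of a semistable fibration $\pi:\mathcal X\to C$ with a section and smooth total space.

The group $\operatorname{Gal}(K_S^{\rm ab}/K)$ has finitely many characters of each order. By Lang–Néron, it suffices to rule out the following for large $n$:

(∗) *There is a connected cyclic cover $C'\to C$ of degree $n$, unramified outside $S$, such that a faithful character occurs in $A(\mathbb C(C'))\otimes\mathbb C$.*

### 4.1. Preparations over $\mathbb C$

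Let $\mathbb V=R^1\pi_*\mathbb Q$ on the smooth locus, identified with the homology of $J$. We use these results of Deligne [De, §§4.1–4.2]:

- $\mathbb V$ is semisimple, and rank-one subsystems of $\mathbb V_{\mathbb C}$ have finite order.
- The centre $\mathfrak Z$ of $\operatorname{End}(\mathbb V)$ has Hodge type $(0,0)$, so it lies in $\operatorname{End}(J)\otimes\mathbb Q$.
- By the theorem of the fixed part, the subsystem $\mathbb V_A$ belonging to $A$ has no nonzero subsystem with finite monodromy.

The isotypic components $\mathbb V_\theta$ of $\mathbb V_{\mathbb C}$ are indexed by the homomorphisms $\theta:\mathfrak Z\to\mathbb C$. Let $e\in\mathfrak Z\otimes\overline{\mathbb Q}$ be the projector onto the non-unitary ones. Let $(H,\nabla,F)$ be the $e$-part of the logarithmic Gauss–Manin bundle, with its Hodge subbundle. Its residues are nilpotent.

**(a)** *$H^0((H/F)\otimes L)=0$ whenever $\deg L\le0$.*

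The logarithmic Higgs bundle $F\oplus H/F$ is polystable of degree zero, and its summands with zero Higgs field correspond to unitary summands of the local system [Sim]. A nonzero section would give a line subbundle of $H/F$ of degree at least zero. It is killed by the Higgs field, so it would be such a summand. There are none.

**(b)** *There is a rational differential operator $\Lambda:H\otimes\Omega^1\to F$ with $\Lambda\circ\nabla|_F=1$.*

Choose rational bases and a rational vector field $\partial$. Then $\nabla_\partial|_F$ is a matrix $Q$ over $\mathcal D=K\langle\partial\rangle$. The module $\mathcal D^{\operatorname{rk}F}/\mathcal D^{\operatorname{rk}H}Q$ is finite-dimensional over $K$. Its local solutions are the flat sections of $H$ lying in $F$. The continuations of such a section span a subsystem inside $F$, which is unitary because the polarization is definite there. So there are no nonzero solutions, and the module is zero by Cauchy's theorem. Thus $Q$ has a left inverse.

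Choose $D\supset S$ containing the singular fibres, and such that the bases, $\partial$ and the coefficients of $\Lambda$ are regular off $D$, with the bases and $\partial$ nondegenerate there. Enlarge $D$ until:

**(c)** *$H^1(H\otimes\Omega\otimes L)=0$ whenever $\deg L\ge-|S|$.*

If $L$ has a logarithmic connection, substitute that connection for $\partial$ in $\Lambda$. This gives a left inverse of $\nabla|_{F\otimes L}$. Its poles lie on $D$ and have order at most some $b\ge1$ independent of $L$. Put $E=H\otimes\Omega(bD)$. The operator $1-\nabla\Lambda$ kills $\nabla(F\otimes L)$, so it defines a *Manin map*
$$\mu:Y(L)\to H^0(E\otimes L),\qquad(\eta_0,\eta_1,h)\mapsto\eta_i-\nabla\Lambda\eta_i .$$
It is compatible with horizontal inclusions of line bundles and is defined in families.

Fix a point $x_0$ and an embedding of sheaves $E\subset\mathcal O(ax_0)^{r}$ with $a\ge2g(C)+|S|$. For $-|S|\le d\le0$, let $\mathcal L$ be the Poincaré bundle on $C\times\operatorname{Pic}^d$, trivialized along $x_0$. Let $\Theta$ be a theta divisor. Define vector bundles on $\operatorname{Pic}^d$ by
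$$\mathcal E=\mathrm{pr}_*\mathcal L(ax_0)^{\oplus r},\qquad \mathcal Q=R^1\mathrm{pr}_*((H/F)\otimes\mathcal L).$$
The dual of the Picard bundle is ample [ACGH, VII.2]. Hence there are $\varepsilon,\gamma>0$ such that:

**(d)** *The $\mathbb Q$-twist $\mathcal E^\vee\langle-\varepsilon\Theta\rangle$ is ample, and $\mathcal Q$ is a subbundle of a sum of copies of $\mathcal O(\gamma\Theta)$.*

### 4.2. Reduction modulo $p$

Spread everything out over a finitely generated ring $\mathcal R\subset\mathbb C$, étale over a polynomial ring over $\mathbb Z$. After localizing, all the properties in §4.1 from (a) onward hold on every geometric fibre, with the same constants. For (a) and (c), it is enough to check degrees $0$ and $-|S|$ respectively, and to use semicontinuity and properness of $\operatorname{Pic}^d$. For (d), use openness of ampleness.

For every large $p$, the ring $\mathcal R$ embeds in $W$: take a $k$-point, lift its coordinates to algebraically independent elements, and apply Hensel's lemma. Extend the embedding to an isomorphism $\mathbb C\cong\overline{W[1/p]}$.

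Choose $p$ as in §3, split completely in $\mathfrak Z$. Relative logarithmic crystalline cohomology makes the Gauss–Manin bundle of $\pi$ a datum [Kat, HK]. Since $e\in\mathfrak Z\otimes\mathbb Q_p$, it commutes with Frobenius. So $(H,\nabla,F)$ underlies a datum too.

Let $L$ be a line bundle on $C_k$ with logarithmic connection and $-|S|\le\deg L\le0$. By (a), (b) and (c), both complexes of §2.1 have cohomology only in degree one, and
$$0\to Y(L)\xrightarrow{\iota}M(L)\to H^1((H/F)\otimes L)\to0 \tag{3}$$
is exact. By Riemann–Roch, $\dim Y(L)\le R$ for a constant $R$.

Call $g=(L,s)$ *good* if $\{s_x\}<1-b/p$ for all $x\in S$. In any finite subgroup of $\mathfrak P$, the proportion of elements that are not good is at most $b|S|/p$.

**Lemma 4.** *If $p^{j-1}g$ is good, then $\mu$ is injective on $Y(L_j(g))$.*

*Proof.* The residue of $L_j(g)$ is $-\lfloor p\{p^{j-1}s_x\}\rfloor$ at $x\in S$, and zero on $D\setminus S$. So it is never congruent to one of $1,\dots,b$.

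Suppose $\mu(\eta_0,\eta_1,h)=0$. Then $\eta_i=\nabla h_i$, where $h_i=\Lambda\eta_i$ has poles of order at most $b$. If $h_i$ had a pole of order $q\ge1$, then $\nabla$ would act on its leading coefficient by a nilpotent operator plus the nonzero scalar $\operatorname{res}(L_j)-q$. Then $\eta_i$ would not be logarithmic. So $h_i$ is regular. Finally $h=\Lambda\nabla h=h_1-h_0$, and the cocycle is a coboundary. ∎

### 4.3. Points give many nonzero orbits

Assume (∗). Since $p\nmid n$, the cover extends to a tame cover over $W$ [SGA1, XIII]. Let $G\subset\mathfrak P$ be its character group.

**Lemma 5.** *There is a set $G_0\subset G$ with $|G_0|\ge\varphi(n)/\dim\mathfrak Z$ such that $P_j(g)\ne0$ for all $g\in G_0$ and all $j$.*

*Proof.* Let $U'\subset C'$ be the preimage of $C\setminus D$. By Kummer theory and Lang–Néron, $A(\mathbb C(C'))\otimes\mathbb Q$ injects into $H^1(U',\mathbb V_A)$. Let $c\ne0$ be the class of a point in the faithful part.

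The components $c_{\chi,\theta}$ are permuted by $\operatorname{Aut}(\mathbb C)$. If $c_{\chi,\theta}\neq0$, some conjugate of $\mathbb V_\theta$ is non-unitary. Otherwise the sum of these conjugates would be unitary and preserve a lattice, so it would have finite monodromy, although it meets $\mathbb V_A$. We may thus take $\mathbb V_\theta$ non-unitary. Conjugating over $\theta(\mathfrak Z)$ shows that $ec$ has at least $\varphi(n)/\dim\mathfrak Z$ nonzero character components. Let $G_0$ be the set of these characters.

The minimal resolution $\mathcal X'$ of $\mathcal X\times_CC'$ is smooth and projective over $W$, and semistable over $C'$. Up to sign, $c$ is the Leray component of the Chern class of a line bundle of fibre degree zero on $\mathcal X'_{\mathbb C}$. It therefore lies in the first step of the Hodge filtration, which is computed by the filtered logarithmic de Rham complex [Zu, §§13, 15]. Thus $ec\in Y'[1/p]$.

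By good reduction, the Galois group of $W[1/p]$ acts trivially on $\mathrm{NS}(\mathcal X'_{\mathbb C})\otimes\mathbb Q$. Taking a norm and extending over $W$, we see that a multiple of this Chern class comes from a line bundle on $\mathcal X'$. Frobenius acts by $p$ on crystalline first Chern classes. The logarithmic crystalline Leray spectral sequence is Frobenius-equivariant, so $\Phi(ec)=p\,ec$.

Both $Y'$ and $M'$ are torsion-free, because the corresponding groups $\mathbb H^0$ vanish modulo $p$. Each orbit of $\chi\mapsto\chi^p$ defines an idempotent in $\mathbb Z_p[\Gamma]$, which commutes with $\Phi$. For an orbit meeting $G_0$, apply this idempotent to $ec$, and scale by a power of $p$ so that the result lies in $Y'\setminus pY'$.

The reduction is nonzero. By Lemma 1 and the injectivity of $\iota$, if one component in the orbit vanished, then all would. So none vanishes, and Lemma 1 gives the claim. ∎

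### 4.4. Few line bundles support long orbits

**Lemma 6.** *For $p$ large, consider the elements $g=(L,s)\in\mathfrak P$, with $s\in[0,1)^S$, such that $g,pg,\dots,p^Rg$ are good and $P_{R+1}(g)\ne0$. At most $p^{O(1)}$ line bundles $L$ occur.*

*Proof.* This is clear in genus zero. In general, fix $\deg L$ and $\lfloor p^{R+1}s\rfloor$, for which there are $p^{O(1)}$ choices. Let $L$ vary in $\Pi=\operatorname{Pic}^{\deg L}(C_k)$. Then $L_j$ and $P_j$ are defined for $j\le R+1$. Let $\Sigma\subset\Pi$ be the constructible set where $P_{R+1}\neq0$.

The map $\nu_j:L\mapsto L_j$ is multiplication by $p^j$ up to translation, so $\nu_j^*\Theta\equiv p^{2j}\Theta$. By (3) and cohomology and base change, we have exact sequences of vector bundles
$$0\to\mathcal Y_j\to\mathcal M_j\to\nu_j^*\mathcal Q\to0$$
on $\Pi$. The formula for $\Psi$ gives maps $\mathrm{Fr}^*\mathcal Y_j\to\mathcal M_{j+1}$, where $\mathrm{Fr}$ is absolute Frobenius. By Lemma 4, $\mu$ makes $\mathcal Y_j$ a subbundle of $\nu_j^*\mathcal E$. In $K$-theory,
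$$[\mathcal Y_j]=\nu_j^*\big([R\mathrm{pr}_*(H\otimes\Omega\otimes\mathcal L)]-[R\mathrm{pr}_*(F\otimes\mathcal L)]\big), \tag{4}$$
and the class in parentheses is defined over $\mathcal R$.

*Step 1: $\Sigma$ is finite.* Otherwise there is a nonconstant map from a smooth projective curve $\Delta$ to $\Pi$, landing generically in $\Sigma$. Put $d_\Delta=\deg_\Delta\Theta>0$. Let $\mathcal P_j\subset\mathcal Y_j|_\Delta$ be the subbundle with general fibre $P_j$. It is nonzero for $j\le R+1$. Define
$$u_j=-\frac{\deg\mathcal P_j}{p^{2j}d_\Delta}.$$
By (d), $u_j\ge\varepsilon$. By (4), $u_1\le\gamma_1$ for a constant $\gamma_1$.

Let $I$ be the image of $\mathrm{Fr}^*\mathcal P_j\to\mathcal M_{j+1}|_\Delta$. The kernel is a subsheaf of a pullback of $\mathcal E$, so it has degree at most zero. Hence $\deg I\ge p\deg\mathcal P_j$.

The bundle $\mathcal P_{j+1}$ is the saturation of $I\cap\mathcal Y_{j+1}$. The quotient $I/(I\cap\mathcal Y_{j+1})$ embeds in $\nu_{j+1}^*\mathcal Q|_\Delta$. By (d), after enlarging $\gamma_1$, it has degree at most $\gamma_1p^{2j+2}d_\Delta$. Therefore
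$$u_{j+1}\le u_j/p+\gamma_1,$$
and so $u_j\le2\gamma_1$ for all $j$.

If $\mathcal P_{j+1}$ and $\mathcal P_j$ had the same rank, this quotient would be torsion-free of rank zero, hence zero. That would give $\varepsilon\le u_{j+1}\le2\gamma_1/p$, which is false for large $p$. So the rank drops at every step. This contradicts $\operatorname{rk}\mathcal P_1\le R$ and $\mathcal P_{R+1}\ne0$.

*Step 2: counting.* Let $Z_1$ be the bundle of lines in $\mathcal Y_1$, and put $\xi=c_1(\mathcal O(1))$. By (d), $\xi$ is ample and $\xi-\varepsilon p^2\Theta$ is nef. For a closed subset $Z$, let $\operatorname{Deg}Z$ be the sum of the $\xi$-degrees of its irreducible components. The number $\operatorname{Deg}Z_1$ is a Segre number of $\mathcal Y_1$, so it is $p^{O(1)}$ by (4).

Start with the tautological map $t_1:\mathcal O(-1)\to\mathcal Y_1$. Given $t_j:\mathcal O(-p^{j-1})\to\mathcal Y_j$ on $Z_j$, let $Z_{j+1}\subset Z_j$ be the reduced zero locus of
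$$\mathcal O(-p^j)\xrightarrow{\ \Psi\circ\mathrm{Fr}^*t_j\ }\mathcal M_{j+1}\to\nu_{j+1}^*\mathcal Q .$$
Let $t_{j+1}$ be the induced map to $\mathcal Y_{j+1}$ on $Z_{j+1}$.

By (d), $Z_{j+1}$ is cut out in $Z_j$ by sections of a line bundle of class $\zeta=p^j\xi+\gamma p^{2j+2}\Theta$. The class $N\xi-\zeta$ is nef for some $1\le N=p^{O(1)}$. On an integral subvariety, either all these sections vanish, or one of them cuts out a divisor whose degree is at most $N$ times that of the subvariety. Induction on dimension gives $\operatorname{Deg}Z_{j+1}\le N^{\dim Z_1}\operatorname{Deg}Z_j$.

Thus $Z_{R+1}$ has $p^{O(1)}$ irreducible components. The set $\Sigma$ is the image of the open subset where $t_{R+1}\neq0$. Since $\Sigma$ is finite, each component contributes at most one point. ∎

### 4.5. Proof of Proposition 3

Assume (∗) with $n$ large. By Lemma 5 and (2), there are $\gg\varphi(n)$ elements of $G$ satisfying the conditions of Lemma 6. Sort them by $L$, and by the box of side $p^{-m-2}$ in $[0,1)^S$ that contains $s$. There are only $p^{O(m)}=n^{o(1)}$ classes, so two distinct elements lie in one class. Their difference is $(\mathcal O,\lambda)$ with $0<|\lambda|\le p^{-m-1}$.

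Apply Proposition 2 with $\delta=1$ and $B=4a$. By (2), there is a non-exceptional $g\in G_0$ such that $p^jg$ is good. Take $0\ne c_0\in P_{j+1}(g)$ and its sequence $c_i$. By Lemma 4, $\mu(c_0)\ne0$.

Since $\deg L+\sum s_x=0$ and $\sum v_x=0$,
$$\deg(N_i+N_{i+1})\le\frac{|v|}2<1,\qquad \deg(N_0\cap N_B)\le-\frac{B|v|}2<-a .$$
By the first inequality and (a), $\iota$ is injective on $Y(N_i+N_{i+1})$. So $c_i$ and $c_{i+1}$ agree there, and all the $\mu(c_i)$ are the same rational section.

This section lies in $H^0(E\otimes(N_0\cap N_B))$. That space is zero by the second inequality, since $E\subset\mathcal O(ax_0)^r$. This is a contradiction. ∎

## 5. Constant abelian varieties

Let $f\in K=\mathbb C(C)$ be a function that is not a proper power. Let $C_n$ be the smooth projective curve $z^n=f$.

**Proposition 7.** *For a complex abelian variety $A_0$, the rank of $\operatorname{Hom}(\operatorname{Jac}C_n,A_0)$ is bounded.*

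*Proof.* We may take $A_0$ simple, of dimension $d_0$. It suffices to show that for large $n$ there is no nonzero homomorphism $\psi$ in the faithful part of this group. Suppose there is one.

Take $S=D=\operatorname{supp}\operatorname{div}f$. Spread out $(C,f,A_0)$ and pass to $W$ as in §4.2, with $p$ as in §3. By good reduction, $\psi$ is defined over $W$. Put $\mathbf M=H^1_{\rm dR}(C_n/W)$ and $\mathbf D=H^1_{\rm dR}(A_0/W)[1/p]$. The map $\psi^*:\mathbf D\to\mathbf M[1/p]$ is injective and respects Frobenius and the Hodge filtration $F^1$.

*Step 1: a lattice.* By Galois conjugation, $\psi^*$ has a nonzero $\chi$-component for every faithful $\chi$. By complex conjugation, at least half of these components are nonzero on $F^1\mathbf D$. Call an orbit of $\chi\mapsto\chi^p$ *marked* if it contains such a character.

Rescale the part of $\psi^*$ in each marked orbit by a power of $p$, so that it maps $H^0(A_0/W,\Omega^1)$ into $\mathbf M$ but not into $p\mathbf M$. The resulting map $w$ is still injective and respects $\Phi$ and $F^1$. Put $\mathbf N=w^{-1}\mathbf M$ and $\mathbf N^1=\mathbf N\cap F^1\mathbf D$. Then
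$$\Phi(\mathbf N+p^{-1}\mathbf N^1)=\mathbf N. \tag{5}$$
The inclusion $\subset$ is inherited from $\mathbf M$, and equality holds because $\det\Phi$ has valuation $d_0$.

*Step 2: many nonzero components.* Use bars for reduction modulo $p$. Write $\Psi=\Phi/p$ on $\bar{\mathbf N}^1$ and on $F^1\bar{\mathbf M}$. By (5),
$$\bar{\mathbf N}=\Phi(\bar{\mathbf N})\oplus\Psi(\bar{\mathbf N}^1),\qquad \ker\Phi=\bar{\mathbf N}^1,$$
and $\Psi$ is injective on $\bar{\mathbf N}^1$. The components $w_\chi:\bar{\mathbf N}\to\bar{\mathbf M}$ satisfy $w_{\chi^p}\Phi=\Phi w_\chi$ and $w_{\chi^p}\Psi=\Psi w_\chi$.

The subspace $V=\bar{\mathbf N}^1+\sum_{0\le i<2d_0}\Phi^i\Psi(\bar{\mathbf N}^1)$ is $\Phi$-stable. Counting dimensions gives $V=\Phi(V)\oplus\Psi(\bar{\mathbf N}^1)$. So if $w_\chi$ kills $V$, then so does $w_{\chi^p}$, and hence so does every component in the orbit. This cannot happen on a marked orbit.

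If $2d_0+1$ consecutive components kill $\bar{\mathbf N}^1$, the last of them kills $V$. Hence the set $G_0=\{\chi:w_\chi(\bar{\mathbf N}^1)\ne0\}$ has at least $\varphi(n)/(4d_0+2)$ elements.

*Step 3: a datum.* Take $H=\mathbf N^\vee\otimes\mathcal O_C$, $F=(\mathbf N^1)^\perp\otimes\mathcal O_C$ and $\nabla=d$. Let Frobenius be $p$ times the contragredient of $\Phi$. By (5), this is a datum.

The map $w$, viewed in $\mathbf N^\vee\otimes\mathbf M$, gives a class $c\in Y'$ with $\Phi(\iota c)=p\,\iota c$. The module $M'$ is torsion-free, being a sum of copies of the first logarithmic de Rham cohomology of $C_n$. So Lemma 1 applies. The group $G$ is generated by $(\mathcal O,\lambda)$ with $\lambda=n^{-1}\operatorname{div}f$.

For real $u$, put $N(u)=\mathcal O(\lfloor u\operatorname{div}f\rfloor)$ on $C_k$. A nonzero global section has divisor exactly $-u\operatorname{div}f$, by degree. Let $q$ be the gcd of the orders of $f$. The class of $q^{-1}\operatorname{div}f$ has order $q$, since $f$ is not a proper power, and it keeps this order modulo $p\nmid q$. Hence:

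$$\textit{a nonzero section of }N(u)\textit{ exists only for }u\in\mathbb Z,\textit{ and it is a multiple of }f^{-u}. \tag{6}$$

For a twist $N$ of $\mathcal O$, the kernel of $\iota$ on $Y(N)$ is spanned by the classes $(h\,dy,h\,dy,0)$ with $h$ constant and $y\in H^0(N)$. Each $L_j(g)$ is some $N(u)$ with $u\in p^jn^{-1}\mathbb Z$. If such a $u$ is an integer, then $p\mid u$ and $d(f^{-u})=0$. So $\iota$ is injective on every $Y(L_j(g))$. The dimensions of these spaces are bounded by Riemann–Roch.

*Step 4: a substitute for the Manin map.* For $c'=(\eta_0,\eta_1,h)\in Y(N)$, the forms $\eta_i$ modulo $F$ glue to a section $\omega(c')$ of $(H/F)\otimes\Omega\otimes N$. View it as a tuple of rational $1$-forms, and put
$$\mu(c')=\omega(c')-(\deg f)^{-1}f^*f_*\,\omega(c'),$$
where $f_*$ is the trace. The projector used here is $k(f)$-linear and kills $k(f)\,df$. It preserves the global sections of $\Omega(f^*0)$. Consequently, for $c'\in Y(N(u))$,
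$$f^{\lfloor u\rfloor}\mu(c')\in H^0\big((H/F)\otimes\Omega(f^*0)\big). \tag{7}$$

For a component $c_\chi$ of our class, $\omega(c_\chi)$ times a power of $z$ is the tuple of regular forms on $C_{n,k}$ given by $w_\chi|_{\bar{\mathbf N}^1}$. Their traces under $z:C_{n,k}\to\mathbb P^1$ are regular, hence zero. So $f_*\omega(c_\chi)=0$, and $\mu(c_\chi)=\omega(c_\chi)\ne0$ for $\chi\in G_0$.

*Step 5: conclusion.* Let $Q$ be the lcm of the orders of $f$. Apply Proposition 2 with $\delta=1/Q$ and a large constant $B$. This is possible by (2). We obtain $v=v_0\operatorname{div}f$ with
$$\frac1{4Q\deg f}<v_0<\frac1Q.$$
By (2) again, some non-exceptional $g$ has $p^{j+1}g\in G_0$. Let $c_0\in P_{j+1}(g)$ be the corresponding component of $c$, so that $\mu(c_0)\ne0$. We have $N_i=N(u+iv_0)$ for some $u$.

The function $u'\mapsto\lfloor u'\operatorname{div}f\rfloor$ is upper semicontinuous, and locally constant off $Q^{-1}\mathbb Z$. Since $v_0<1/Q$, the sum $N_i+N_{i+1}$ lies in some $N(u')$. By (6), its sections lie in $k(f)$. So $\mu$ kills the kernel of $\iota$ on $Y(N_i+N_{i+1})$, and all the $\mu(c_i)$ are equal.

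Apply (7) at $i=0$ and at $i=B$. It shows that $f^{\lfloor u\rfloor}\mu(c_0)$ is a tuple of sections of $\Omega(f^*0-\lfloor Bv_0\rfloor f^*\infty)$. For $B$ large in terms of $(C,f)$, this bundle has negative degree. So $\mu(c_0)=0$, a contradiction. ∎

## 6. Proofs of the main results

**Theorem B.** We may assume $f$ is nonconstant. Lang–Néron ranks are invariant under isogeny and do not decrease in finite extensions. After a finite extension, $A$ is isogenous to $A_1\times A_0$, where $A_1$ has no isotrivial factor and $A_0$ is constant. Replace $f$ by a root that is not a proper power. Apply Proposition 3 to $A_1$. Apply Proposition 7 to $A_0$, using $\mathrm{LN}(A_0,\mathbb C(C_n))=\operatorname{Hom}(\operatorname{Jac}C_n,A_0)$. ∎

**Theorem A.** If $\dim X=1$, then $\rho(X_n)=\kappa=0$. Otherwise choose a smooth projective compactification $\bar X\to C$, with generic fibre $\bar X_\eta$. Choose smooth projective compactifications $\bar X_n\to C_n$ of $X_n$ whose generic fibres are base changes of $\bar X_\eta$. Then $\rho(X_n)$ is the dimension of $\mathrm{NS}(\bar X_n)_{\mathbb Q}$ modulo the boundary components.

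We use the Shioda–Tate formula [Kah]. The only relations among fibre components say that all full fibres are equivalent. The quotient of $\mathrm{NS}(\bar X_n)_{\mathbb Q}$ by their span has dimension at most
$$\operatorname{rk}\mathrm{LN}(\operatorname{Pic}^0\bar X_\eta,\mathbb C(C_n))+\operatorname{rk}\mathrm{NS}(\bar X_{\bar\eta}).$$
This is bounded, by Theorem B. The number of horizontal boundary components is bounded too.

The boundary contains a full fibre. So the fibre components, modulo the vertical boundary components, span a space of dimension $\sum(m_b-1)$, summed over the nonempty fibres of $X_n\to C_n$. This sum is $\kappa n$, because $C_n\to C$ is étale of degree $n$ over the image of $X$. Thus $\rho(X_n)=\kappa n+O(1)$.

For $d\mid n$, pullback identifies the span of divisor classes on $X_d$ with the $\operatorname{Gal}(X_n/X_d)$-invariants of the span on $X_n$. Hence $\rho(X_n)=\sum_{d\mid n}\varphi(d)a_d$, where the integer $a_d$ is the multiplicity of a character of order $d$. Möbius inversion gives $\varphi(n)(a_n-\kappa)=O(n^{1/2})$. So $a_n=\kappa$ for all large $n$, and
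$$\rho(X_n)-\kappa n=\sum_{d\mid n}\varphi(d)(a_d-\kappa)$$
is periodic. ∎

**Theorem C.** Enlarge $S$ to contain the places of bad reduction. Let $\pi'$ be the commutator subgroup of $\pi_1(C\setminus S)$. By Deligne's results in §4.1, the $\pi'$-invariants of $\mathbb V_{A,\mathbb C}$ form a sum of rank-one systems of finite order, so they vanish. Therefore $(\mathbb V_{A,\mathbb Z}\otimes\mathbb Q/\mathbb Z)^{\pi'}$ is finite. So the torsion subgroup of $A(K_S^{\rm ab})$ is finite, say of order $t$.

By Proposition 3, there is a finite subextension $K'$ with $A(K')\otimes\mathbb Q=A(K_S^{\rm ab})\otimes\mathbb Q$. For $P\in A(K_S^{\rm ab})$ and $\sigma$ fixing $K'$, the point $\sigma P-P$ is torsion. Hence $tP\in A(K')$. Multiplication by $t$ thus maps $A(K_S^{\rm ab})$ into a finitely generated group, with finite kernel. ∎

**Corollary D.** By Torelli's theorem, the Jacobian of the curve has a nonzero quotient $A$ with no isotrivial factor. The curve admits a finite map to $A$. By Theorem C, $A(K_S^{\rm ab})=A(K')$ for a finite subextension $K'$. So the $K_S^{\rm ab}$-points of the curve have bounded degree over $K'$. Since $\operatorname{Gal}(K_S^{\rm ab}/K')$ is topologically finitely generated, they all lie in one finite extension. The Manin–Grauert theorem [Ma, Gr] shows that there are finitely many. ∎

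## References

[ACGH] E. Arbarello, M. Cornalba, P. Griffiths, J. Harris, *Geometry of Algebraic Curves I*, Springer, 1985.

[Be] L. Berger, *Elliptic curves with bounded ranks in function field towers*, arXiv:1105.6083.

[Ch] C.-L. Chai, *A note on Manin's theorem of the kernel*, Amer. J. Math. 113 (1991).

[CS] E. Costa, E. C. Sertöz, *Effective obstruction to lifting Tate classes from positive characteristic*, arXiv:2003.11037.

[De] P. Deligne, *Théorie de Hodge II*, Publ. Math. IHÉS 40 (1971).

[DI] P. Deligne, L. Illusie, *Relèvements modulo $p^2$ et décomposition du complexe de de Rham*, Invent. Math. 89 (1987).

[El] J. Ellenberg, *Selmer groups and Mordell–Weil groups of elliptic curves over towers of function fields*, Compositio Math. 142 (2006).

[Fa] L. Fastenberg, *Mordell–Weil groups in procyclic extensions of a function field*, Duke Math. J. 89 (1997).

[Gr] H. Grauert, *Mordells Vermutung über rationale Punkte auf algebraischen Kurven und Funktionenkörper*, Publ. Math. IHÉS 25 (1965).

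[HK] O. Hyodo, K. Kato, *Semi-stable reduction and crystalline cohomology with logarithmic poles*, Astérisque 223 (1994).

[Kah] B. Kahn, *Démonstration géométrique du théorème de Lang–Néron et formules de Shioda–Tate*, Fields Inst. Commun. 56 (2009).

[Kat] K. Kato, *Logarithmic structures of Fontaine–Illusie*, in *Algebraic Analysis, Geometry, and Number Theory*, Johns Hopkins, 1989.

[KR] A. Küronya, S. Rollenske, *Simple cyclic covers of the plane and Seshadri constants of some general hypersurfaces in weighted projective space*, arXiv:2012.02549.

[Ma] Yu. Manin, *Rational points of algebraic curves over function fields*, Izv. Akad. Nauk SSSR 27 (1963).

[Pa] A. Pacheco, *Selmer groups of abelian varieties in extensions of function fields*, Math. Z. 261 (2009).

[Pál] A. Pál, *Hodge theory and the Mordell–Weil rank of elliptic curves over extensions of function fields*, J. Number Theory 137 (2014).

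[Ra] M. Raynaud, *Courbes sur une variété abélienne et points de torsion*, Invent. Math. 71 (1983).

[SGA1] A. Grothendieck, *Revêtements étales et groupe fondamental*, Lecture Notes in Math. 224.

[Sh] T. Shioda, *An explicit algorithm for computing the Picard number of certain algebraic surfaces*, Amer. J. Math. 108 (1986).

[Sil] J. Silverman, *The rank of elliptic surfaces in unramified abelian towers*, J. reine angew. Math. 577 (2004).

[Sim] C. Simpson, *Harmonic bundles on noncompact curves*, J. Amer. Math. Soc. 3 (1990).

[St] P. Stiller, *The Picard numbers of elliptic surfaces with many symmetries*, Pacific J. Math. 128 (1987).

[U1] D. Ulmer, *Elliptic curves with large rank over function fields*, Ann. of Math. 155 (2002).

[U2] D. Ulmer, *CRM lectures on curves and Jacobians over function fields*, arXiv:1203.5573.

[U3] D. Ulmer, *On Mordell–Weil groups of Jacobians over function fields*, J. Inst. Math. Jussieu 12 (2013).

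[UZ] D. Ulmer, Yu. Zarhin, *Ranks of Jacobians in towers of function fields*, Math. Res. Lett. 17 (2010).

[Zu] S. Zucker, *Hodge theory with degenerating coefficients*, Ann. of Math. 109 (1979).
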